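\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\M}{\mathcal M}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Rigidity and scaling in the planar two-well problem]{Two-well rigidity with long interfaces and the energy scaling of the planar two-well problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative rigidity estimate for planar frame-indifferent two-well energies which remains effective when the phase boundaries are very long. We apply it to the singularly perturbed two-well problem, for wells of equal determinant and affine boundary data in the relative interior of the quasiconvex hull. The minimal energy is shown to exceed the cost of one interface by the factor $\exp(|\log\eps|^{1/2+o(1)})$. The lower bound comes from an incompatible one-well field, whose curl loses a fixed fraction of its mass under coarse-graining. The upper bound is an explicit construction.
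\end{abstract}
\maketitle

\section{Introduction}

Martensitic transformations, the mechanism behind the shape-memory effect, produce fine mixtures of variants of a crystal lattice. The nonlinear theory of {\sc J.~Ball} and {\sc R.~D.~James} \cite{BJ87,BJ92} explains why such mixtures form, but not how much interface they need. In this paper we answer this question for the model case of the theory, two wells of equal determinant in the plane.

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. After a linear change of variables (see Section~\ref{sec:model}), the stress-free states form the set
\begin{equation}\label{eq:K}
K=SO(2)A\cup SO(2)B=\{G\in\R^{2\times2}:\ \det G=1,\ |Ge_1|=|Ge_2|=\kappa\},\qquad \kappa>1 .
\end{equation}
By \cite{BJ92}, the quasiconvex hull of $K$ is the closure of
\[
U:=\{G\in\R^{2\times2}:\ \det G=1,\ |Ge_1|<\kappa,\ |Ge_2|<\kappa\}.
\]
For an energy density $W$ comparable to $\dist^2(\cdot,K)$, consider the singularly perturbed functional
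\begin{equation}\label{eq:I}
I_\eps(y):=\frac1{\eps^2}\int_\Omega W(\nabla y)\,dx+\eps^2\int_\Omega|\nabla^2y|^2\,dx .
\end{equation}
With this normalization, one interface has energy of order one \cite{CS}. We study
\[
m_\eps(F):=\inf\{I_\eps(y):\ y\in H^2(\Omega;\R^2),\ y=Fx\text{ on }\partial\Omega\},\qquad F\in U .
\]
{\sc S.~M\"uller} and {\sc V.~\v Sver\'ak} \cite{MS} showed by convex integration that these boundary values are attained by Lipschitz maps with $\nabla y\in K$. By a theorem of {\sc G.~Dolzmann} and {\sc S.~M\"uller} \cite{DM}, such maps have infinite surface energy, and hence $m_\eps(F)\to\infty$. The rate of divergence measures the complexity of convex integration solutions. Its study was begun by {\sc A.~Lorent} \cite{Lo06,Lo09}, with the aim of proving a lower bound by a power of $1/\eps$. To our knowledge no quantitative lower bound is available in the literature, and the published upper bounds are powers of $1/\eps$.

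The first part of the paper contains a quantitative form of the Dolzmann--M\"uller theorem. We call a Lipschitz map $y_0$ a \emph{laminate} if $\nabla y_0\in K$ almost everywhere and one of $\partial_1y_0$, $\partial_2y_0$ is constant.

\begin{theorem}[Simplified statement of Theorem~\ref{thm:rig}]
Let $Q=(0,1)^2$, let $y\in H^1(Q;\R^2)$, and let $\M\in BV(Q;\{A,B\})$ be a phase indicator with $\|\dist(\nabla y,SO(2)\M)\|_{L^2(Q)}\le\xi\le1$. Then there is a laminate $y_0$ such that
\[
\|\nabla y-\nabla y_0\|_{L^1(Q)}\le C\big(1+|D\M|(Q)\big)^{1/2}\exp\big(-c|\log\xi|^{1/2}\big),
\]
where $c,C>0$ depend only on $\kappa$.
\end{theorem}

The proof has a parallel in an idea of {\sc E.~Davoli} and {\sc M.~Friedrich} \cite{DF}. For wells with one rank-one connection, they replace $\nabla y$ by a field which is close to a \emph{single} well but is no longer a gradient. They observe that its curl vanishes on interfaces with the rank-one normal, and they make the remaining curl small by an anisotropic penalization. The wells \eqref{eq:K} have two rank-one connections, and the field playing this role is
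\begin{equation}\label{eq:gamma}
\gamma:=(\partial_1y\,|\,0),\qquad \operatorname{curl}\gamma=-\partial_{12}y .
\end{equation}
Both phases give values of $\gamma$ on the same circle, and the curl vanishes on twin interfaces of either orientation.

We have no anisotropic penalization, so at the smallest scale the curl may be as large as the total interface. What we show is that it must \emph{cancel}: each time $y$ is mollified on a much larger scale, a fixed fraction of the mass of the curl is lost. A loss of a factor $e^{-cN}$ takes $N$ steps, each of scale ratio $2^N$. This is the origin of the square root.

The second part of the paper applies this estimate and shows that it is essentially optimal.

\begin{theorem}[Scaling law]\label{thm:main}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, let $W$ satisfy {\rm H1.--H2.} of Section~\ref{sec:model}, and let $F\in U$. Then there are $c,C>0$ such that, for all sufficiently small $\eps$,
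\[
\exp\Big(c\sqrt{|\log\eps|}\Big)\le m_\eps(F)\le\exp\Big(C\sqrt{|\log\eps|\,\log|\log\eps|}\Big).
\]
\end{theorem}

Thus $m_\eps(F)=\exp(|\log\eps|^{1/2+o(1)})$. The minimal energy grows faster than every power of $|\log\eps|$, but no power-law lower bound holds. The two exponents differ by the factor $(\log|\log\eps|)^{1/2}$, which we have not been able to remove.

For the upper bound, we fill all but a fraction $h$ of a region with exact twins. The twins need a length of interface of about $1/h$. The remaining region, however, is a union of thin layers whose perimeter exceeds the original one only by a logarithmic factor, so the procedure can be repeated cheaply. We borrow the pyramids of {\sc A.~Cellina} \cite{Ce} and the volume-preserving rhombus of {\sc S.~Conti} and {\sc F.~Theil} \cite{CT,Co}.

Section~\ref{sec:model} fixes the setting. The rigidity estimate is proved in Section~\ref{sec:rig}, and the scaling law in Section~\ref{sec:scal}.

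\subsection*{Notation}
We write $(a\,|\,b)$ for the matrix with columns $a,b$, and $Q_h(x)$ for the open square of side $h$ centered at $x$. Squares and rectangles have sides parallel to the axes. We set $s_+=\max\{s,0\}$, and $|E|$ is the area of $E$. The constants $c,C$ may change from line to line.

\section{The model}\label{sec:model}

We assume that $W:\R^{2\times2}\to[0,\infty)$ is continuous and satisfies:
\begin{itemize}
\item[H1.] (Two wells) $W$ vanishes on $K=SO(2)A\cup SO(2)B$, where $\det A=\det B>0$ and the two wells are distinct;
\item[H2.] (Growth) $c_1\dist^2(\cdot,K)\le W\le c_2\dist^2(\cdot,K)$ for some $c_1,c_2>0$.
\end{itemize}
The matrix $A^TA-B^TB$ is nonzero, and it is indefinite because the determinants agree. Hence there is a basis $f_1,f_2$ with $|Af_i|=|Bf_i|$. We normalize it so that $|Af_1|=|Af_2|$ and $\det(Af_1|Af_2)=1$. In the corresponding coordinates $K$ has the form \eqref{eq:K}, and the energy changes only by bounded factors. We use \eqref{eq:K} from now on. Identifying $\R^2$ with $\mathbb C$, we have
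\begin{equation}\label{eq:Kc}
K=\big\{(a\,|\,b):\ |a|=\kappa,\ b/a\in\{\omega_A,\omega_B\}\big\},\qquad \omega_A=e^{i\alpha},\quad\omega_B=e^{i(\pi-\alpha)},
\end{equation}
where $\alpha\in(0,\pi/2)$ and $\sin\alpha=\kappa^{-2}$.

Together with \eqref{eq:I} we treat, for $\varrho\in[1,2]$ and $\nabla y\in BV$, the sharp-interface energy
\[
J_\eps(y):=\frac1{\eps^2}\int_\Omega\dist^\varrho(\nabla y,K)\,dx+|D\nabla y|(\Omega).
\]
Up to normalization, the case $\varrho=1$ is the functional of \cite{Lo06}. Throughout, $E_\eps$ stands for either $I_\eps$ or $J_\eps$.

\section{Two-well rigidity}\label{sec:rig}

The main result of this section is the following.

\begin{theorem}[Rigidity with long interfaces]\label{thm:rig}
There is $c_*=c_*(\kappa)>0$ with the following property. For every rectangle $R$ there is $C=C(R,\kappa)$ such that, whenever $y\in W^{1,4/3}(R;\R^2)$, $\M\in BV(R;\{A,B\})$ and $\xi\in(0,1]$ satisfy
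\[
\|\dist(\nabla y,SO(2)\M)\|_{L^{4/3}(R)}\le\xi,
\]
there is a laminate $y_0$ with
\begin{equation}\label{eq:rig}
\|\nabla y-\nabla y_0\|_{L^1(R)}\le C\big(1+|D\M|(R)\big)^{1/2}\exp\big(-c_*|\log\xi|^{1/2}\big).
\end{equation}
\end{theorem}

\begin{remark}[Optimality]
The maps constructed in Section~\ref{sec:proof} stay at a fixed distance from all laminates, because their mean gradient lies in $U$. They show that $|\log\xi|^{1/2}$ cannot be replaced by a higher power of $|\log\xi|$, even if any other power of $1+|D\M|(R)$ is allowed in \eqref{eq:rig}. We do not claim that the rate is optimal when $|D\M|(R)$ stays bounded.
\end{remark}

We first compare the theorem with earlier estimates. Subsection~\ref{sec:curl} contains the key lemma on the curl, Subsection~\ref{sec:phases} two facts on phase indicators, and Subsection~\ref{sec:rigproof} the proof.

\subsection{Theorem~\ref{thm:rig} among the rigidity estimates for compatible wells}
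In \cite{DM} it is shown that exact solutions with $\nabla y\in BV$ are locally laminates. By compactness this extends to approximate solutions with bounded surface energy, but without a rate. The quantitative estimates of \cite{CS,CC,JL} assume that the surface energy is \emph{small}, and conclude that one phase dominates. The estimate of \cite{DF} allows both phases, but requires a separate bound on the second derivatives transversal to the lamination. In the geometrically linear theory, {\sc A.~Capella} and {\sc F.~Otto} \cite{CO} prove closeness to laminates with polynomial dependence on the surface energy. Theorem~\ref{thm:main} shows that such a result is false for the wells \eqref{eq:K}. Theorem~\ref{thm:rig} needs no assumption on the surface energy, and it is effective as long as this is smaller than $\exp(c_*|\log\xi|^{1/2})$.

\subsection{Cancellation in the curl of the one-well field}\label{sec:curl}
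The curl in \eqref{eq:gamma} resembles the entropy production for the eikonal equation \cite{JK}. We now show that it cannot keep a fixed direction. The reason is that a vector on a circle which moves in a fixed direction can only jump to its mirror image, and a reflection changes the sign of the determinant.

\begin{lemma}[Cancellation]\label{lem:cancel}
For every $M\ge\kappa$ there are $\eta\in(0,\frac12]$ and $C>0$, depending only on $M$ and $\kappa$, such that for every square $Q$ of side $h$ and every $w\in C^2(\overline Q;\R^2)$ with $|\nabla w|\le M$,
\begin{equation}\label{eq:cancel}
\Big|\fint_Q\partial_{12}w\Big|\le(1-\eta)\fint_Q|\partial_{12}w|+\frac Ch\Big(\fint_Q\dist(\nabla w,K)\Big)^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
By scaling, $Q=(0,1)^2$. Put $u=\partial_1w$, $v=\partial_2w$, $\mu=\partial_2u=\partial_1v$, $m=\int_Q|\mu|$, and $D=\int_Q\dist(\nabla w,K)$. We will choose, in this order, a small $\delta$, a large integer $n$, a small $\delta'$, and a small $\eta$.

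Suppose that \eqref{eq:cancel} fails with $C=\eta^{-1/3}$. Then $m>0$ and $D\le\eta m^3$. If $e$ is the unit vector in the direction of $\int_Q\mu$, then
\[
\rho:=|\mu|-\mu\cdot e\ge0,\qquad \int_Q\rho\le\eta m .
\]
Since $|\int_Q\mu|\le2M$, we also have $m\le4M$.

\step{Step I: Choice of sample points.}
We draw points independently with law $|\mu|\,dx/m$. Call $x$ \emph{regular} if
\begin{equation}\label{eq:regular}
\int_J\rho\,d\mathcal H^1\le\delta^2\int_J|\mu|\,d\mathcal H^1
\end{equation}
for every horizontal or vertical segment $J\subset\overline Q$ containing $x$. On each line we apply the weak $(1,1)$ inequality, with constant $2$, for the uncentered maximal function relative to the measure $|\mu|\,d\mathcal H^1$. It shows that a point fails to be regular with probability at most $4\eta\delta^{-2}$.

If $x$ is regular, then \eqref{eq:regular} and $|u|,|v|\le M$ give $\int_J|\mu|\le4M$ for the two full segments through $x$. Hence, on the event that $x$ is regular, each coordinate of $x$ has density at most $4M/m$.

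Set $\lambda=\delta'm$ and $x*x':=(x_1,x_2')$. Call the ordered pair $(x,x')$ \emph{good} if:
\begin{itemize}
\item[(a)] $x$ and $x'$ are regular;
\item[(b)] the integral of $|\mu|$ is at least $\lambda$ on each of the segments $[x,x*x']$ and $[x',x*x']$;
\item[(c)] $\dist(\nabla w(x*x'),K)\le\delta\lambda$.
\end{itemize}
For fixed $x'$, the points $x$ which violate the first condition in (b) have $|\mu|$-mass at most $2\lambda$ on each vertical line. The second condition is symmetric, so (b) fails with probability at most $4\delta'$. By the density bound, the probability that (a) holds and (c) fails is at most
\[
\Big(\frac{4M}m\Big)^2\frac D{\delta\lambda}\le\frac{16M^2\eta}{\delta\delta'} .
\]
Given $\delta$ and $n$, we choose $\delta'$ and then $\eta$ so small that a pair is good with probability larger than $1-n^{-2}$. Then there are points $x^1,\dots,x^n$ such that $(x^i,x^j)$ is good for all $i\ne j$. By (b), their first coordinates are distinct, and so are their second coordinates.

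\step{Step II: Passing a sample point acts as a reflection.}
Let $\sigma$ be the reflection $\sigma a=a-2(a\cdot e)e$. Suppose that $x_2^j<x_2^i<x_2^k$, and put $u^-=u(x^i*x^j)$ and $u^+=u(x^i*x^k)$. Let $V$ be the integral of $|\mu|$ over the vertical segment between these two points, so that $\lambda\le V\le4M$. By \eqref{eq:regular}, the chord $d=u^+-u^-$ satisfies $d\cdot e\ge(1-\delta^2)V$ and $|d|\le V$. Therefore $|d\cdot e^\perp|\le2\delta V$. By (c),
\[
|d\cdot(u^++u^-)|=\big||u^+|^2-|u^-|^2\big|\le4M\delta\lambda\le4M\delta V .
\]
It follows that $|(u^++u^-)\cdot e|\le16M\delta$, and so
\begin{equation}\label{eq:reflect}
|u^+-\sigma u^-|\le C\delta,\qquad C=C(M).
\end{equation}

Discard the indices of the lowest, highest, leftmost and rightmost points. For a remaining index $i$, let $u_i=u(x^i*x^j)$ with $x^j$ the lowest point. By \eqref{eq:reflect}, up to an error $C\delta$,
\[
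u(x^i*x^j)=\begin{cases}u_i&\text{if }x_2^j<x_2^i,\\ \sigma u_i&\text{if }x_2^j>x_2^i.\end{cases}
\]
The same argument on horizontal lines gives a vector $v_i$ such that, up to an error $C\delta$,
\[
v(x^j*x^i)=\begin{cases}v_i&\text{if }x_1^j<x_1^i,\\ \sigma v_i&\text{if }x_1^j>x_1^i.\end{cases}
\]

\step{Step III: Conclusion.}
If $n$ is large in terms of $\delta$ and $M$, two of the remaining indices $i\ne j$ satisfy $|u_i-u_j|+|v_i-v_j|\le\delta$. Exchanging $i$ and $j$ reverses both of the orderings in Step II. Hence
\[
|\nabla w(x^j*x^i)-\sigma\nabla w(x^i*x^j)|\le C\delta .
\]
By (c), both gradients have determinant $1+O(\delta)$, whereas $\det\sigma=-1$. This is a contradiction if $\delta$ is small in terms of $M$ and $\kappa$.
\end{proof}

\subsection{Phase indicators}\label{sec:phases}
We use the rigidity estimate of \cite{FJM} in its $L^p$ form \cite[Section 2.4]{CS}: for $1<p<\infty$ and a bounded Lipschitz domain, every gradient has $L^p$-distance from a suitable constant rotation at most $C\|\dist(\nabla y,SO(2))\|_{L^p}$, and $C$ is invariant under dilations.

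\begin{lemma}[Estimate on a square]\label{lem:square}
Let $Q$ be a square of side $h$, and let $f=\dist(\nabla y,SO(2)\M)$ and $\pi=|D\M|(Q)/h$. There is $G\in K$ with
\[
\fint_Q|\nabla y-G|\le C\Big(\fint_Qf^{4/3}\Big)^{3/4}+C\min\{1,\pi^{3/2}\},\qquad C=C(\kappa).
\]
\end{lemma}

\begin{proof}
Suppose that $\M=A$ on at least half of $Q$. By the relative isoperimetric inequality, $\{\M=B\}$ fills a fraction at most $C\min\{1,\pi^2\}$ of $Q$. Moreover $\dist(\nabla y,SO(2)A)\le f+C\chi_{\{\M=B\}}$. Apply the rigidity estimate with $p=4/3$ to $y\circ A^{-1}$. The case in which $B$ prevails is the same.
\end{proof}

The next lemma is the isotropic part of the decomposition into phases in \cite{DF}.

\begin{lemma}[Decomposition into phases]\label{lem:phases}
Let $\eps\le1$, let $y=Fx$ on $\partial\Omega$, and let $E=E_\eps(y)<\infty$. There is $\M\in BV(\Omega;\{A,B\})$ with
\[
|D\M|(\Omega)\le CE,\qquad\|\dist(\nabla y,SO(2)\M)\|_{L^{4/3}(\Omega)}\le C\eps^{1/2}(1+E).
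\]
\end{lemma}

\begin{proof}
Let $d_0$ be the distance between the wells and $\phi=\dist(\nabla y,SO(2)A)$. The truncation of $\phi$ to $[d_0/3,d_0/2]$ has total variation at most $CE$. This is clear for $J_\eps$. For $I_\eps$ it follows from $2\sqrt W|\nabla^2y|\le\eps^{-2}W+\eps^2|\nabla^2y|^2$, because $W\ge c$ where $d_0/3<\phi<d_0/2$. By the coarea formula, $\{\phi<s\}$ has perimeter at most $CE$ for some $s\in(d_0/3,d_0/2)$. Set $\M=A$ on this set and $\M=B$ elsewhere. Then $f:=\dist(\nabla y,SO(2)\M)\le C\dist(\nabla y,K)$.

For $I_\eps$ we obtain $\|f\|_{L^2}\le C\eps E^{1/2}$. For $J_\eps$ we have $\|f\|_{L^1}\le C\eps(1+E)$. The Sobolev inequality in $BV$ and $\fint_\Omega\nabla y=F$ also give $\|f\|_{L^2}\le C(1+E)$, and we conclude by interpolation.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rig}}\label{sec:rigproof}

\begin{proof}
The left-hand side of \eqref{eq:rig} is bounded for any laminate, so we may assume that $\xi$ is small. By density we may also assume that $y$ is smooth on $\overline R$. Put $P=|D\M|(R)$ and $f=\dist(\nabla y,SO(2)\M)$. Let $N$ be the largest integer with $\xi\le2^{-3N(N+2)}$, so that $N\ge\frac12|\log\xi|^{1/2}$. Set
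\[
\theta=2^{-N},\qquad h_j=\theta^{j+1}\quad(0\le j\le N).
\]
Note that $\xi^{1/3}\le\theta h_N$.

\step{Step I: Mollifications.}
Let $k_h=h^{-2}\chi_{Q_h(0)}$ and $\varphi_h=k_h*k_h$. Define
\[
w_N=y*\varphi_{h_N},\qquad w_j=w_{j+1}*\varphi_{h_j}\quad(0\le j<N).
\]
Then $w_j$ is the convolution of $y$ with a probability density which is supported in $\overline{Q_{4h_j}(0)}$, is bounded by $h_j^{-2}$, and has gradient bounded by $Ch_j^{-3}$. On $R_j=\{x:\ Q_{4h_j}(x)\subset R\}$ put
\[
\pi_j(x)=\frac{|D\M|(Q_{4h_j}(x))}{h_j},\qquad\xi_j(x)=\Big(\fint_{Q_{4h_j}(x)}f^{4/3}\Big)^{3/4}.
\]
We have $\xi_j\le\xi h_j^{-3/2}\le1$. By Fubini's theorem,
\begin{equation}\label{eq:fubini}
\int_{R_j}\pi_j\le16h_jP,\qquad\int_{R_j}\xi_j^{4/3}\le\xi^{4/3}.
\end{equation}
Lemma~\ref{lem:square} shows that $|\nabla w_j|\le M$ on $R_j$ for some $M=M(\kappa)$, and that
\begin{equation}\label{eq:apriori}
\dist(\nabla w_j,K)\le C(\xi_j+\pi_j),\qquad|\partial_{12}w_j|\le\frac C{h_j}\big(\xi_j+\min\{\pi_j,\pi_j^{3/2}\}\big).
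\end{equation}
Let $\eta=\eta(\kappa)$ be the constant of Lemma~\ref{lem:cancel} for this $M$.

\step{Step II: Decay of the curl.}
Let $j<N$ and $x\in R_j$. For $x'\in Q_{2h_j}(x)$ we have $Q_{4h_{j+1}}(x')\subset Q_{4h_j}(x)$. Thus \eqref{eq:apriori} and Fubini's theorem give
\[
\fint_{Q_{2h_j}(x)}\dist(\nabla w_{j+1},K)\le C\big(\xi_j(x)+\theta\pi_j(x)\big).
\]
Apply Lemma~\ref{lem:cancel} to $w_{j+1}$ on $Q_{h_j}(x')$ and average over $x'\in Q_{h_j}(x)$. We obtain
\[
|\partial_{12}w_j|\le(1-\eta)\,|\partial_{12}w_{j+1}|*\varphi_{h_j}+\frac C{h_j}\big(\xi_j^{1/3}+(\theta\pi_j)^{1/3}\big)\qquad\text{on }R_j .
\]
By the second estimate in \eqref{eq:apriori}, the term $(\theta\pi_j)^{1/3}$ may be replaced by
\[
\min\{(\theta\pi_j)^{1/3},\pi_j^{3/2}\}\le(\theta\pi_j)^{1/7}\pi_j^{6/7}=\theta^{1/7}\pi_j .
\]
Set $\Lambda_j=\int_{R_j}|\partial_{12}w_j|$. Integrating, and using \eqref{eq:fubini} and $\xi^{1/3}\le\theta h_j$, we find
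\[
\Lambda_j\le(1-\eta)\Lambda_{j+1}+C\theta^{1/7}(1+P).
\]
Moreover $\Lambda_N\le C(1+P)$ by \eqref{eq:fubini} and \eqref{eq:apriori}. Therefore
\begin{equation}\label{eq:Lambda}
\Lambda_0\le C\tau,\qquad\tau:=(1+P)e^{-c_0N},\qquad c_0:=\min\{\eta,\tfrac17\log2\}.
\end{equation}
It suffices to find a laminate at distance at most $C\sqrt\tau$, and we may assume that $\tau\le1$.

\step{Step III: Separation of variables.}
Let $R'\subset R_0$ be the rectangle formed by those squares of a grid of side $h_0$ whose fivefold dilates lie in $R$. Then $|R\setminus R'|\le Ch_0$. Applying Lemma~\ref{lem:square} on the dilates and summing, we get
\[
\int_{R'}|\nabla y-\nabla w_0|\le C(h_0P+\xi)\le C\tau .
\]
Let $a(x_1)$ be the vertical average of $\partial_1w_0$ in $R'$, and $b(x_2)$ the horizontal average of $\partial_2w_0$. Both are bounded by $M$. From \eqref{eq:Lambda} we deduce
\begin{equation}\label{eq:sep}
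\int_{R'}|\nabla y-(a\,|\,b)|\le C\tau,\qquad\int_{R'}\dist((a\,|\,b),K)\le C\tau .
\end{equation}

\step{Step IV: One of the two factors is almost constant.}
For vectors $a,a',b,b'$ of length at most $M$, let $\Delta$ be the sum of the distances from $K$ of the matrices $(a|b)$, $(a|b')$, $(a'|b)$, $(a'|b')$. We claim that
\begin{equation}\label{eq:four}
|a-a'|\,|b-b'|\le C\Delta .
\end{equation}
We may assume that $\Delta$ is small. By \eqref{eq:Kc}, each of the four quotients is within $C\Delta$ of $\omega_A$ or $\omega_B$. We have $(b/a)(b'/a')=(b/a')(b'/a)$, and the numbers $\omega_A^2$, $\omega_A\omega_B$, $\omega_B^2$ are distinct. Hence $b/a$ is within $C\Delta$ of $b/a'$ or of $b'/a$. This proves \eqref{eq:four}.

Integrate \eqref{eq:four} for $a(x_1),a(x_1'),b(x_2),b(x_2')$ and use \eqref{eq:sep}. It follows that one of the two functions, say $a$, is within $C\sqrt\tau$ of a constant in $L^1$. By \eqref{eq:sep}, this constant $a_0$ can be taken of length $\kappa$. Let $b_0(x_2)$ be a point of $\{\omega_Aa_0,\omega_Ba_0\}$ nearest to $b(x_2)$, and extend $b_0$ by $\omega_Aa_0$. Then $(a_0\,|\,b_0)$ is the gradient of a laminate $y_0$, and \eqref{eq:sep} gives $\|\nabla y-\nabla y_0\|_{L^1(R')}\le C\sqrt\tau$. The set $R\setminus R'$ contributes at most $C(h_0+\xi)$. This proves \eqref{eq:rig} with $c_*=c_0/4$.
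\end{proof}

\section{The two-well problem with affine boundary data}\label{sec:scal}

We now prove Theorem~\ref{thm:main}. After recalling related results, we state the two bounds in Subsection~\ref{sec:results}. They are proved in Subsection~\ref{sec:proof}, up to two constructions which occupy Subsections~\ref{sec:stretch} and~\ref{sec:twin}.

\subsection{Earlier scaling laws}
If the boundary datum is the average of a simple laminate, the minimal energy is governed by branching and follows a power law. This was found by {\sc R.~V.~Kohn} and {\sc S.~M\"uller} \cite{KM} in a scalar model, and by {\sc A.~Chan} and {\sc S.~Conti} \cite{ChC} for two frame-indifferent wells. For $F\in U$, the problem is related to a finite element problem in \cite{Lo06,Lo09}. Exact solutions with a small amount of fractional Sobolev regularity are constructed in \cite{DPR}, and the link between such regularity and energy scaling is discussed in \cite{RTZ}.

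Square roots of logarithms are also known for the Tartar square \cite{RT,Ma}. In that case there are no exact solutions and the energy is close to that of a homogeneous state. Here it is close to that of a single interface.

\subsection{The two bounds}\label{sec:results}
Let $\Omega$ be a bounded Lipschitz domain and $F\in U$. Theorem~\ref{thm:main} is the case $E_\eps=I_\eps$ of the next two statements.

\begin{proposition}[Lower bound]\label{prop:lower}
For all sufficiently small $\eps$, every $y$ with $y=Fx$ on $\partial\Omega$ satisfies
\[
E_\eps(y)\ge\exp(c_*|\log\eps|^{1/2}),
\]
where $c_*$ is the constant of Theorem~\ref{thm:rig}.
\end{proposition}

\begin{theorem}[Upper bound]\label{thm:upper}
There is $C>0$ such that, for all sufficiently small $\eps$, there is $y$ with $y=Fx$ near $\partial\Omega$ and
\[
E_\eps(y)\le\exp\big(C(|\log\eps|\log|\log\eps|)^{1/2}\big).
\]
\end{theorem}

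\subsection{Proof of the scaling law}\label{sec:proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Suppose that the bound fails for maps $y_j$ with $\eps_j\to0$. By Lemma~\ref{lem:phases}, a subsequence converges weakly in $W^{1,4/3}$ to a map $y$ with $y=Fx$ on $\partial\Omega$. Moreover, for large $j$, Theorem~\ref{thm:rig} applies with $\xi=\eps_j^{1/3}$ on every rectangle $R\subset\Omega$. The right-hand side of \eqref{eq:rig} is at most
\[
C\exp\Big(\Big(\frac12-\frac1{\sqrt3}\Big)c_*|\log\eps_j|^{1/2}\Big)\to0 .
\]
Thus $y$ is Lipschitz, and
\begin{equation}\label{eq:type}
\text{on every rectangle in $\Omega$, one of $\partial_1y$, $\partial_2y$ is a constant of length $\kappa$.}
\end{equation}

Suppose that $\partial_1y$ is not constant in any neighborhood of some $x\in\Omega$. Let $J$ be the maximal open vertical segment in $\Omega$ through $x$. Each compact subsegment containing $x$ lies in a rectangle in $\Omega$, and by \eqref{eq:type} the derivative $\partial_2y$ is a constant of length $\kappa$ there. So $y$ is affine on $J$ with speed $\kappa$. This is impossible, since $y=Fx$ at the endpoints of $J$ and $|Fe_2|<\kappa$.

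Hence $\partial_1y$ is constant in $\Omega$, and by symmetry so is $\partial_2y$. Then $\nabla y=F$, which contradicts \eqref{eq:type}.
\end{proof}

For the upper bound we need some terminology. A \emph{cell} is a bounded connected open polygonal set $D$ with connected boundary, and $\Per D=\mathcal H^1(\partial D)$. A parallelogram is \emph{$C$-regular} if it has diameter at most $C$ and contains a disc of radius $1/C$. A \emph{pattern with datum $G$} on a parallelogram $\mathcal P$ is a Lipschitz map $y$ with $y=Gx$ on $\partial\mathcal P$ and $\nabla y\in\overline U$, which is affine on each of finitely many disjoint cells covering $\mathcal P$ up to a null set.

The first pattern stretches all horizontal lines almost to the maximal length.

\begin{proposition}[Stretching]\label{prop:stretch}
For every compact set $\mathcal C\subset U$ there is $C>0$ with the following property. For $G\in\mathcal C$ and $0<h\le1/C$, there is a pattern with datum $G$ on a $C$-regular parallelogram which has at most $C$ cells, all convex, and satisfies
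\[
|\partial_1y|=\kappa-h,\qquad|\partial_2y|\le\kappa-1/C\qquad\text{a.e.}
\]
\end{proposition}

The second pattern fills most of a stretched region with exact twins. It is essential that the set $\mathcal C_*$ below does not depend on $\beta$.

\begin{proposition}[Twinning]\label{prop:twin}
There are a compact set $\mathcal C_*\subset U$ and $C>0$, depending only on $\kappa$, with the following property. Let $\beta>0$, $0<h\le h_0(\beta,\kappa)$ and $0<\delta\le\frac12$. Let $\det G=1$, $|Ge_1|=\kappa-h$ and $|Ge_2|\le\kappa-\beta$. Then there is a pattern with datum $G$ on a $C$-regular parallelogram, whose cells have total perimeter at most $Ch^{-1}\log(1/\delta)$ and are of three kinds:
\begin{itemize}
\item[(i)] \emph{pure} cells, on which $\nabla y\in K$;
\item[(ii)] \emph{active} cells, on which $\nabla y\in\mathcal C_*$, of total area at most $Ch$ and total perimeter at most $C$;
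\item[(iii)] \emph{idle} cells, of total area at most $C\delta$.
\end{itemize}
\end{proposition}

We postpone the proofs of these propositions and first derive the upper bound.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Put $\delta=\eps^2$, $L=\log(1/\delta)$, $h=\exp(-\sqrt{L\log L})$ and $\mathcal C=\mathcal C_*\cup\{F\}$.

\step{Step I: Covering a cell.}
For a cell $D\subset\Omega$ and $s>0$,
\[
|\{x\in D:\ \dist(x,\partial D)<s\}|\le Cs\Per D .
\]
Indeed, if $\Per D\ge s$, the connected set $\partial D$ is covered by $C\Per D/s$ discs of radius $s$. Otherwise $|D|\le C(\Per D)^2\le Cs\Per D$.

Given a $C$-regular parallelogram $\mathcal P$, consider the nested dyadic grids that it generates. Take the maximal grid elements of scale at least $\delta$ which are contained in $D$. Those of scale $s$ lie within $Cs$ of $\partial D$, so their total perimeter is at most $C\Per D$. We thus obtain disjoint homothetic copies of $\mathcal P$, of total perimeter at most $CL\Per D$, which cover $D$ up to a set of area at most $C\delta\Per D$.

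\step{Step II: Iteration.}
Start from $y=Fx$. As active cells take the maximal dyadic squares of side at least $\delta$ in $\{x\in\Omega:\dist(x,\partial\Omega)>\delta\}$. Their total perimeter is at most $CL$. The rest of $\Omega$, of area at most $C\delta$, is declared idle.

Suppose that after $j$ rounds the active cells have total perimeter $P_j$, total area $V_j$, and gradients in $\mathcal C$. Cover each of them as in Step I, and insert rescaled copies of the pattern of Proposition~\ref{prop:stretch}. Cover each resulting cell again, and insert rescaled copies of the pattern of Proposition~\ref{prop:twin}. Additive constants are chosen so that $y$ stays continuous. Whatever is left uncovered is declared idle. The new active cells satisfy
\[
P_{j+1}\le CL^2P_j,\qquad V_{j+1}\le ChV_j .
\]
The round creates edges of total length at most $Ch^{-1}L^3P_j$, and an idle set of area at most $C\delta(1+LP_j)$.

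We stop after $n=\lceil2\sqrt{L/\log L}\,\rceil$ rounds. Then $V_n\le C\delta$ and $\sum_{j\le n}P_j\le\exp(C\sqrt{L\log L})$. Since $\nabla y$ takes values in the bounded set $\overline U$, we obtain
\begin{equation}\label{eq:pw}
\delta^{-1}|\{\nabla y\notin K\}|+|D\nabla y|(\Omega)\le\exp\big(C\sqrt{L\log L}\big).
\end{equation}
This proves the theorem for $J_\eps$.

\step{Step III: Mollification.}
Extend $y$ by $Fx$, and let $y_\delta$ be its convolution with a radial mollifier of radius $\delta/2$. Then $y_\delta=Fx$ near $\partial\Omega$. Since $\nabla y$ is bounded,
\[
\int_\Omega|\nabla y_\delta-\nabla y|^2\le C\delta|D\nabla y|(\Omega),\qquad\int_\Omega|\nabla^2y_\delta|^2\le C\delta^{-1}|D\nabla y|(\Omega).
\]
By H2.\ and \eqref{eq:pw}, the bound for $I_\eps(y_\delta)$ follows.
\end{proof}

\subsection{Construction of the stretching pattern}\label{sec:stretch}
We remove the constraint $\det\nabla y=1$ by the classical device of a generating function. In a plane with coordinates $(X,t)$, identify the quadratic form $H=p\,dX^2+2q\,dX\,dt+r\,dt^2$ with $(p,q,r)$. For $q>0$ put
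\[
G(H)=\frac1q\begin{pmatrix}1&-r\\p&q^2-pr\end{pmatrix}.
\]
This parametrizes the matrices with $\det G=1$ and $G_{11}>0$. We have $q^2(|G(H)e_i|^2-\kappa^2)=\Gamma_i(H)$, where
\[
\Gamma_1=1+p^2-\kappa^2q^2,\qquad\Gamma_2=r^2+(q^2-pr)^2-\kappa^2q^2 .
\]
Thus $G(H)\in U$ if and only if $H$ lies in $\mathcal U:=\{q>0,\ \Gamma_1<0,\ \Gamma_2<0\}$, and $G(H)\in K$ if and only if $\Gamma_1=\Gamma_2=0$.

Let $S\in C^1(\R^2)$ be quadratic on each of finitely many polygonal pieces, with $q>0$ for all its Hessians. Then $T(X,t)=(\partial_tS,t)$ is a piecewise affine homeomorphism of the plane. By the chain rule, the map $y$ defined by
\[
y\circ T=(X,\partial_XS)\qquad\text{satisfies}\qquad\nabla y\circ T=G(D^2S).
\]
Suppose that the Hessians lie in $\overline{\mathcal U}$, and that $S=\frac12H_0+\phi$, where $H_0$ is read as a quadratic polynomial and $\phi$ is supported in a parallelogram. Then $y$ is a pattern with datum $G(H_0)$ on a linear image of that parallelogram. In our constructions the Hessians are bounded and $q\ge1/\kappa$, so $T$ changes lengths and areas only by bounded factors. It therefore suffices to construct $\phi$. Since $K$ and $U$ are invariant under rotations from the left, we may rotate the datum as we like.

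\begin{proof}[Proof of Proposition~\ref{prop:stretch}]
Rotate $G$ so that $Ge_2$ is a positive multiple of $e_2$. Then $G=G(H_0)$ with $H_0=(p,q,0)$ and $q=|Ge_2|$. Put $\kappa'=\kappa-h$ and $\bar p=(\kappa'^2q^2-1)^{1/2}$. For small $h$ we have $\bar p\ge|p|+c$. All constants in this proof are uniform in $G\in\mathcal C$ and $h$.

\step{Step I: Two pyramids.}
Let $a=\bar p-p$. For small $|w|$, let $b(w)$ be the solution near $\bar p+p$ of
\[
1+(p-b)^2=\kappa'^2(q-bw)^2 .
\]
Then $b'(0)=-\kappa'^2q\,b(0)/\bar p$ is bounded away from zero. Fix a small $\ell>0$. By continuity there are $w_1,w_2>0$, comparable to $\ell$, such that
\begin{equation}\label{eq:balance}
w_1\tilde w_1=w_2\tilde w_2=\ell^2,\qquad\text{where}\quad b_1=b(w_1),\quad b_2=b(-w_2),\quad\tilde w_i=\frac{b_iw_i}{a+b_i}.
\end{equation}
For $X\ge0$ define
\[
\zeta(X,t)=\Big(\min\big\{aX,\ b_1(w_1(1-t)-X),\ b_2(w_2(1+t)-X)\big\}\Big)_+,
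\]
and extend it by $\zeta(-X,-t)=-\zeta(X,t)$. The support of $\zeta$ is a parallelogram $\mathcal P$. By the choice of $a,b_1,b_2$,
\begin{equation}\label{eq:eik}
1+(p+\partial_X\zeta)^2=\kappa'^2(q+\partial_t\zeta)^2\qquad\text{a.e.\ in }\mathcal P .
\end{equation}

\step{Step II: The horizontal integrals vanish.}
In $\{X\ge0\}$ the graph of $\zeta$ is a pyramid over a triangle with vertices $(0,\pm1)$ and a third vertex at level $t_1=(w_1-w_2)/(w_1+w_2)$. Its apex lies at level $(\tilde w_1-\tilde w_2)/(\tilde w_1+\tilde w_2)$, which equals $-t_1$ by \eqref{eq:balance}.

Let $m(t)=\int_0^\infty\zeta\,dX$. For $|t_1|\le|t|\le1$ the cross-section of the pyramid is a triangle, and \eqref{eq:balance} gives $m(t)=\frac12a\ell^2(1-|t|)^2$. On $[-|t_1|,|t_1|]$ the function $m$ is a quadratic polynomial with equal values at the endpoints. So $m$ is even, and $\int_\R\zeta\,dX=m(t)-m(-t)=0$. Consequently
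\[
\phi(X,t):=\int_{-\infty}^X\zeta(X',t)\,dX'
\]
is supported in $\mathcal P$.

\step{Step III: The Hessian of $\phi$.}
All edges of $\zeta$ have bounded slope $dX/dt$. This is clear except for the edge from the apex to the third vertex and its mirror image. There the slope is $(b_1w_1+b_2w_2)/(b_2-b_1)$, which is bounded because $|b_2-b_1|\ge c(w_1+w_2)$.

As no edge is horizontal, $\phi$ is $C^1$. It is quadratic on the convex cells obtained by cutting the faces of $\zeta$ along the horizontal lines through the vertices. We have $|\partial_t\zeta|\le C\ell$. Moreover $\partial_{tt}\phi$ is a sum, over a bounded number of edges, of a jump of $\partial_t\zeta$ times a slope, so $|\partial_{tt}\phi|\le C\ell$.

Thus $|\partial_2y|\le q+C\ell$, while \eqref{eq:eik} says that $|\partial_1y|=\kappa'$. It remains to fix $\ell$ small in terms of $\mathcal C$.
\end{proof}

\subsection{Construction of the twinning pattern}\label{sec:twin}
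We need two preliminary lemmas. The first is a version, for Hessians, of the rhombus in \cite{CT,Co}.

Given $\mu,\nu\in(0,1)$, let $(z_1^0,z_2^0)$ be the intersection of the lines $z_1=\mu(1-z_2)$ and $z_2=\nu(1-z_1)$. Divide the rhombus $\{|z_1|+|z_2|<1\}$ into nine pieces:
\begin{itemize}
\item the \emph{central} rectangle $\{|z_1|<z_1^0,\ |z_2|<z_2^0\}$;
\item two \emph{main} triangles, joining its horizontal sides to $(0,\pm1)$;
\item two \emph{lateral} triangles, joining its vertical sides to $(\pm1,0)$;
\item four remaining triangles, the \emph{wedges}, one along each side of the rhombus.
\end{itemize}

\begin{lemma}[Rhombus]\label{lem:rhombus}
There is $\Psi_{\mu,\nu}\in C^1(\R^2)$, even in each variable and zero outside the rhombus, with Hessian
\begin{align*}
&(dz_1\pm dz_2)^2&&\text{on the wedges in }\{\pm z_1z_2>0\},\\
&-\tfrac{1-\mu}\mu dz_1^2+(1-\mu)dz_2^2&&\text{on the main triangles},\\
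&(1-\nu)dz_1^2-\tfrac{1-\nu}\nu dz_2^2&&\text{on the lateral triangles},\\
&-\tfrac{1-\mu}\mu dz_1^2-\tfrac{1-\nu}\nu dz_2^2&&\text{on the central rectangle}.
\end{align*}
\end{lemma}

\begin{proof}
Extend this field by zero. Its jumps are $(dz_1\pm dz_2)^2$ across the boundary, $\mu^{-1}(dz_1\pm\mu\,dz_2)^2$ from a main triangle to a wedge, and $\nu^{-1}(\nu\,dz_1\pm dz_2)^2$ from a lateral triangle to a wedge. Across the sides of the rectangle they are multiples of $dz_1^2$ or $dz_2^2$. In each case the jump is a multiple of the square of a form vanishing on the edge. So the field is curl-free, and it is the Hessian of a unique function vanishing outside the rhombus. Uniqueness gives the symmetry.
\end{proof}

The second lemma ends a twin inside a neighboring region. For an interval $I$ and $b_-<0<b_+$, let $g_I$ be the $C^1$ function which is supported in $\overline I$, is symmetric about its midpoint, and has second derivative $b_+,b_-,b_+$ on three consecutive subintervals covering $I$. These properties determine it.

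\begin{lemma}[End of a twin]\label{lem:end}
Let $(n,t)$ be affine coordinates, let $|\sigma\vartheta^2b_\pm|\le\frac12$, and let $0<\nu\le\frac12$. There is a $C^1$ function $\Sigma$ such that:
\begin{itemize}
\item[(i)] $\Sigma=\frac\sigma2n_+^2$ outside
\[
Z_I=\{n\le0,\ t\in\overline I\}\cup\{0\le n\le C|I|/\nu,\ t-\sigma\vartheta n\in\overline I\},
\]
and $Z_I$ splits into at most $C$ convex pieces on which $\Sigma$ is quadratic;
\item[(ii)] $\Sigma=g_I(t)$ on $\{n\le\vartheta g_I'(t)\}$;
\item[(iii)] elsewhere $D^2\Sigma$ equals $\sigma\,dn^2$ or lies within $C\nu$ of one of the two forms
\begin{equation}\label{eq:deflected}
b_\pm\,dt^2+\frac\sigma{1-\sigma\vartheta^2b_\pm}\,(dn-\vartheta b_\pm\,dt)^2 .
\end{equation}
\end{itemize}
The constant $C$ depends only on upper bounds for $|\sigma|$, $|\vartheta|$ and $|b_\pm|$.
\end{lemma}

\begin{proof}
Write $g=g_I$. The map $t\mapsto t-\sigma\vartheta^2g'(t)$ is an increasing homeomorphism which is the identity outside $I$. Define $\tilde g$ by
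\[
\tilde g\big(t-\sigma\vartheta^2g'(t)\big)=g(t)-\tfrac12\sigma\vartheta^2g'(t)^2 .
\]
At corresponding points $\tilde g'=g'$. Hence $\tilde g$ has the same form as $g$, with $b_\pm$ replaced by $\tilde b_\pm=b_\pm/(1-\sigma\vartheta^2b_\pm)$. With $s=t-\sigma\vartheta n$, set
\[
\Sigma=g(t)\quad\text{if }n\le\vartheta g'(t),\qquad\Sigma=\tfrac\sigma2n^2+\tilde g(s)\quad\text{if }n\ge\vartheta g'(t).
\]
On the curve $n=\vartheta g'(t)$ both expressions have value $g$, $n$-derivative $0$ and $t$-derivative $g'$. So $\Sigma$ is $C^1$. If $t\in I$ and $n$ lies between $0$ and $\vartheta g'(t)$, then $s\in I$. Therefore $\Sigma=\frac\sigma2n_+^2$ outside $\{n\le0,\,t\in\overline I\}\cup\{n\ge0,\,s\in\overline I\}$. Expanding the squares shows that $\sigma\,dn^2+\tilde b_\pm ds^2$ equals \eqref{eq:deflected}.

It remains to cut off $\tilde g(s)$ for $n\ge n_0:=|\vartheta|\max|g'|$, where $n_0\le C|I|$. Choose $\mu$ with $(1-\mu)/\mu=(1-\nu)|\tilde b_-|/\tilde b_+$, and let $s_I$ be the midpoint of $I$. For $n\ge n_0$ replace $\tilde g(s)$ by
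\[
\frac{\tilde b_+}{1-\nu}\,\frac{|I|^2}4\,\Psi_{\mu,\nu}\Big(\frac{2(s-s_I)}{|I|},\frac{2\nu(n-n_0)}{|I|}\Big).
\]
On $n=n_0$ this function equals $\tilde g(s)$ and has zero $n$-derivative at fixed $s$, so $\Sigma$ remains $C^1$. It vanishes for $s\notin I$ and for $n\ge n_0+|I|/(2\nu)$. By Lemma~\ref{lem:rhombus}, its Hessian is zero or within $C\nu$ of $\tilde b_+ds^2$ or $\tilde b_-ds^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twin}]
Put $r_*=(1-\kappa^{-4})^{1/2}$ and $H(\lambda)=(0,\kappa^{-1},(2\lambda-1)r_*)$ for $\lambda\in[0,1]$. Then $\Gamma_1(H(\lambda))=0$ and $\Gamma_2(H(\lambda))\le0$, with equality only at the two wells $H^+=H(1)$ and $H^-=H(0)$.

Rotate $G$ so that $Ge_1$ is a positive multiple of $e_1$. Then $G=G(H_0)$ with $H_0=(0,(\kappa-h)^{-1},(2\lambda-1)r_*)$. For small $h$, the number $\lambda$ lies in a compact subset of $(0,1)$ which depends only on $\beta$ and $\kappa$. All other estimates below are uniform in $\lambda\in[0,1]$.

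\step{Step I: Directions pointing into $\mathcal U$.}
The derivative of $\Gamma_1$ at $H(\lambda)$ in the direction $(dX-m\,dt)^2=(1,-m,m^2)$ is $2\kappa m$. The derivative of $\Gamma_2$ at $H^\pm$ in this direction is
\[
2(m\pm\kappa r_*)(\pm r_*m-\kappa^{-3}).
\]
Set $N(m)=-\operatorname{sgn}(m)(dX-m\,dt)^2$. For $m\ne0$, the direction $N(m)$ strictly decreases $\Gamma_1$ at every $H(\lambda)$. It strictly decreases $\Gamma_2$ at $H^\pm$ if
\[
\pm m\in(-\kappa r_*,0)\cup(\kappa^{-3}/r_*,\infty).
\]
Fix slopes $m_3^\pm<0<m_1^\pm<m_2^\pm$ which satisfy this condition for the respective sign. Define
\[
m_i=\lambda m_i^++(1-\lambda)m_i^-,\qquad\vartheta_i=\frac{m_i^+-m_i^-}{2r_*},\qquad n_i=X-m_it .
\]
Each $N(m_i)$ strictly decreases every constraint which vanishes at $H(\lambda)$. We have $n_3=\alpha_1n_1-\alpha_2n_2$, where
\[
\alpha_1=\frac{m_2-m_3}{m_2-m_1},\qquad\alpha_2=\frac{m_1-m_3}{m_2-m_1}
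\]
are bounded and bounded away from zero. Define linear coordinates by $z_1+z_2=\alpha_1n_1$ and $z_1-z_2=\alpha_2n_2$, so that $z_2=n_3/2$.

\step{Step II: Two fully stretched triangles.}
For a small $k>0$ consider
\[
S_0=\tfrac12H_0-k\Psi_{\mu,1/2}(z_1,z_2).
\]
On the main triangles its Hessian is $H=H_0+k(1-\mu)(\mu^{-1}dz_1^2-dz_2^2)$. The derivative of $\Gamma_1$ at $H(\lambda)$ in the direction $dz_1^2-dz_2^2=\alpha_1\alpha_2\,dn_1dn_2$ is $\kappa\alpha_1\alpha_2(m_1+m_2)>0$, and $-\Gamma_1(H_0)$ is comparable to $h$. So for fixed $k$ and small $h$ we can choose $\mu$, with $1-\mu$ comparable to $h$, such that $\Gamma_1(H)=0$.

Then $H=H(\lambda)+O(h)$. The quadratic equation $\Gamma_2(H+b\,dt^2)=0$ has two roots
\[
b_+=2(1-\lambda)r_*+O(h),\qquad b_-=-2\lambda r_*+O(h).
\]
For $h\le h_0(\beta,\kappa)$ we have $b_-<0<b_+$. Note that $G(H+b_\pm dt^2)\in K$.

We call the other seven pieces of the rhombus \emph{thin}. Their total area is $O(h)$. Up to $O(h)$, their Hessians are
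\begin{equation}\label{eq:thin}
\begin{gathered}
H(\lambda)+k\alpha_1^2N(m_1),\qquad H(\lambda)+k\alpha_2^2N(m_2),\qquad H(\lambda)+\tfrac k4N(m_3),\\
H(\lambda)+k\big(\tfrac14\alpha_1^2N(m_1)+\tfrac14\alpha_2^2N(m_2)+\tfrac38N(m_3)\big).
\end{gathered}
\end{equation}
Near an interior point of a side of a main triangle, $S_0$ is the sum of a quadratic polynomial with Hessian $H$ and $\frac\sigma2n_+^2$. Here $n=\pm(X-mt)+\mathrm{const}$ vanishes on the side and is positive outside the triangle. The three sides correspond to $i=1,2,3$, with
\[
m=m_i+O(h),\qquad\sigma=\sigma_i+O(h),\qquad\sigma_1=-k\alpha_1^2,\quad\sigma_2=-k\alpha_2^2,\quad\sigma_3=k/4 .
\]

\step{Step III: The set $\mathcal C_*$.}
On the side $i$ we will apply Lemma~\ref{lem:end} with $\vartheta=\pm\vartheta_i$, taking the same sign as in the definition of $n$. The choice of $\vartheta_i$ gives $m+\vartheta_ib_\pm=m_i^\pm+O(h)$. Hence the sum of $H$ and \eqref{eq:deflected} is, up to $O(h)$, of the form
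\begin{equation}\label{eq:ends}
H^\pm+s\,N(m_i^\pm),\qquad k/C\le s\le Ck,
\end{equation}
where $C$ does not depend on the small number $k$.

By Step I and the compactness of $[0,1]$, we can fix $k=k(\kappa)$ so small that $|\sigma\vartheta^2b_\pm|\le\frac12$ and that the forms \eqref{eq:thin} and \eqref{eq:ends}, for all $\lambda\in[0,1]$, lie in a compact subset of $\mathcal U$. Let $\mathcal H\subset\mathcal U$ be a compact neighborhood of that subset, and put $\mathcal C_*=SO(2)G(\mathcal H)$. Fix $\nu=\nu(\kappa)$ so small that the errors $C\nu$ in Lemma~\ref{lem:end}, together with the errors $O(h)$ for small $h$, do not lead out of $\mathcal H$.

\step{Step IV: Insertion of the twins.}
Consider a main triangle. None of its sides is parallel to the $X$-axis, so its vertices have three distinct $t$-coordinates. Let $d(I)$ be the distance of an interval $I$ from these three values. Choose disjoint intervals $I$ with
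\[
|I|\le c\,h\,d(I)
\]
which cover the $t$-range of the triangle, except for the $\delta$-neighborhoods of the three values. At most $Ch^{-1}\log(1/\delta)$ intervals are needed.

The strip $\{t\in I\}$ crosses two sides of the triangle. Since $1-\mu\ge h/C$, the crossing points have distance at least $h\,d(I)/C$ from all other edges of the subdivision of the rhombus. We add $g_I(t)$ to $S_0$ along the strip, and near each of its two ends we replace $\frac\sigma2n_+^2$ by the function $\Sigma$ of Lemma~\ref{lem:end}. By part (ii) of that lemma, these definitions agree in the middle of the strip.

The modification at an end takes place in a disc of radius $C|I|$ centered at a crossing point. If $c$ is small, this radius is less than half the distance to any other edge. So ends on different sides do not interact. On the same side, the sets $Z_I$ have disjoint interiors. Doing this for both main triangles, we obtain a $C^1$ piecewise quadratic function which equals $\frac12H_0$ outside the rhombus.

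\step{Step V: The three kinds of cells.}
Each strip contains three pure cells, with Hessians $H+b_\pm dt^2$. Their total perimeter is at most $Ch^{-1}\log(1/\delta)$.

The parts of the main triangles not covered by strips are idle. They form a bounded number of convex cells, with Hessian $H\in\overline{\mathcal U}$ and total area at most $C\delta$.

All other cells are active, with Hessians in $\mathcal H$. Each end of a strip contributes at most $C$ convex cells of diameter at most $C|I|$. The remaining active cells are the components of the thin pieces after removal of the sets $Z_I$. Each removed set is closed, connected, and meets the boundary of the convex piece from which it is removed. These components are therefore simply connected and have connected boundary. The active cells have total perimeter at most $C+C\sum|I|\le C$ and total area at most $Ch+C\sum|I|^2\le Ch$. This completes the proof.
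\end{proof}

\end{document}
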